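# Pointwise Spectral Asymptotics near Degeneration of Arbitrary Step: the Optimal Remainder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a sum of squares of Hörmander vector fields or, more generally, a non-negative maximally hypoelliptic operator. We prove that near any point of step $r\ge2$ the rescaled kernel of its spectral projector converges, on and off the diagonal, with remainder $O(\lambda^{-1/r})$. The exponent $1/r$ is optimal for every $r\ge 2$, and for $r\ge3$ it is optimal already for sums of squares.

The loss survives integration. On closed equiregular manifolds of step $r\ge4$ the best power saving in Weyl's law for this class of operators lies between $1/r$ and $4/(r-2)$. Thus Hörmander's remainder estimate fails, and no power saving holds independently of the step.

The proofs use a differential inequality for the resolvent and models with almost flat spectral bands.

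## 1. Introduction

Let $M$ be a manifold of dimension $d$ with a smooth positive density. Let $X_1,\dots,X_l$ be smooth real vector fields which, together with their commutators, span every tangent space. We study symmetric non-negative operators with smooth coefficients
$$P=\sum_{|J|\le m}a_J(x)X^J,\qquad X^J=X_{j_1}\cdots X_{j_{|J|}},\tag{1.1}$$
which are *maximally hypoelliptic*: for every compact $K\subset M$
$$\sum_{|J|\le m}\|X^Ju\|\le C_K\bigl(\|Pu\|+\|u\|\bigr)\qquad\forall u\in C_0^\infty(K).\tag{1.2}$$
The basic example is the sum of squares $\sum X_j^*X_j$, see [17]. We fix any non-negative self-adjoint extension of $P$ and denote by $e(x,y,\lambda)$ the kernel of its spectral projector on $[0,\lambda^m]$. For closed $M$ we put $\mathsf N(\lambda)=\int e(x,x,\lambda)\,dx$.

Fix $p\in M$, and let $d_j$ be the dimension of the span at $p$ of the commutators of length at most $j$. The *step* $r$ is the least $j$ with $d_j=d$. Put $w_i=j$ for $d_{j-1}<i\le d_j$, and $Q=\sum w_i$. The structure is *equiregular* if the numbers $d_j$ do not depend on $p$.

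We use *privileged coordinates* centered at $p$, see [2]. In them the pull-back of $hX_j$ by the dilation
$$\delta_hx=(h^{w_1}x_1,\dots,h^{w_d}x_d)$$
equals $\hat X_j+O(h)$ in $C^\infty_{\rm loc}$, with homogeneous polynomial fields $\hat X_j$. Replacing $x_d$ by the integral of the density with respect to $x_d$, we may assume that the density is $dx$. Put $|x|=\max|x_i|^{1/w_i}$. Let $\hat e(x,y,\lambda)$ be the spectral kernel of the Friedrichs extension of
$$\hat P=\sum_{|J|=m}a_J(p)\hat X^J\quad\text{in }L^2(\mathbb R^d).$$

For elliptic operators ($r=1$, $Q=d$) Hörmander [7] proved that $e(p,p,\lambda)=c(p)\lambda^Q+O(\lambda^{Q-1})$. Ivrii [8] asked what happens to pointwise asymptotics near a degeneration which permits *short loops*. He treated the turning points of a Schrödinger operator, where these loops are harmless for $d\ge3$ and require a correction term for $d=2$. We consider the same question for degenerations of arbitrary step.

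For $r\ge2$ the leading term is well understood. It is due to Métivier [11] for equiregular sums of squares; see [3] for singular points, and [5, 10, 12, 16] for other hypoelliptic operators. The general results in [3, 5, 11] have remainder $o(\lambda^Q)$. Sharper results are available in special geometries: see Melrose [9] for contact 3-manifolds, Strichartz [21] for Heisenberg manifolds, and Savale [18], who obtained $O(\lambda^{Q-1})$ for quasi-contact 4-manifolds. These cases suggest that Hörmander's estimate might hold in general. It does not.

**Theorem 1.1.** *Let $P$ satisfy (1.1), (1.2), and let $p$ be any point of step $r\ge2$. Then for all $R,\alpha,\beta$ and all large $\lambda$*
$$\sup_{|x|,|y|\le R}\Bigl|\partial_x^\alpha\partial_y^\beta\Bigl(\lambda^{-Q}e(\delta_{1/\lambda}x,\delta_{1/\lambda}y,\lambda)-\hat e(x,y,1)\Bigr)\Bigr|\le C\lambda^{-1/r}.\tag{1.3}$$
*In particular, with $c(p)=\hat e(0,0,1)$,*
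$$e(p,p,\lambda)=c(p)\lambda^Q+O(\lambda^{Q-1/r}).\tag{1.4}$$
*If $M$ is closed and equiregular, then (1.4) is uniform in $p$, and*
$$\mathsf N(\lambda)=c_M\lambda^Q+O(\lambda^{Q-1/r}),\qquad c_M=\int_Mc(p)\,dp.\tag{1.5}$$

**Theorem 1.2.** *Let $\varepsilon>0$.*

*(i) For every $r\ge2$ there are an operator satisfying (1.1), (1.2) and a point of step $r$ for which (1.4) fails with $1/r$ replaced by $1/r+\varepsilon$.*

*(ii) For every $r\ge3$ there are a sum of squares of polynomial vector fields, a point of step $r$ and a number $R$ for which (1.3) fails with $1/r$ replaced by $1/r+\varepsilon$. It fails already for $x=y$ and $\alpha=\beta=0$.*

The points in Theorem 1.2 are singular. One might expect equiregularity, or integration over $M$, to restore Hörmander's estimate. Even both together do not.

**Theorem 1.3.** *Let $r\ge4$ and $\varepsilon>0$. There are a closed nilmanifold, left-invariant fields $X_j$ of step $r$, and an operator (1.1) with constant $a_J$ satisfying (1.2), such that*
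$$\mathsf N(\lambda)-c_M\lambda^Q\ne O\bigl(\lambda^{Q-\frac4{r-2}-\varepsilon}\bigr).\tag{1.6}$$

**Remark 1.4.** The structure in Theorem 1.3 is real analytic and locally homogeneous, hence equiregular. For $r\ge7$ the estimate $O(\lambda^{Q-1})$ fails by a power of $\lambda$. The operator in this theorem has high order; we do not prove (1.6) for a sum of squares.

**Plan of the paper.** *General idea.* At distance $\rho$ from $p$ and at frequency $\lambda$, the relative difference between $X_j$ and $\hat X_j$ is at most $C\lambda^{r-1}\rho^r$. So the generator of dilations has a positive commutator with $P$ up to distances $\rho\asymp\lambda^{-1+1/r}$. This resolves the spectrum with relative precision $(\lambda\rho)^{-1}=\lambda^{-1/r}$. In our examples loops appear at about this distance. Their actions are quantized, and we make the corresponding eigenvalues almost independent of the other quantum numbers.

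*Section 2* constructs the examples and proves Theorems 1.2 and 1.3.

*Section 3* proves Theorem 1.1, independently of Section 2. We adapt Mourre's method of differential inequalities [13] and use Pleijel's Tauberian formula [15].

*Section 4* contains consequences and remaining questions.

Throughout, $D=-i\partial$. Notation introduced for one model applies to that model only.

## 2. Toy-models

### 2.1. Flattening a spectral band

Let $L=\sum X_j^*X_j$. Let $A,B$ be symmetric operators of the form (1.1), of orders $m_A,m_B$ in the fields $X_j$. Assume that $L,A,B$ have self-adjoint extensions with commuting spectral measures, and that $L\ge0$.

**Proposition 2.1.** *Let $\mu(a,b)$ be smooth and positive for $a,b>0$, with $\mu(t^{m_A}a,t^{m_B}b)=t\mu(a,b)$. Fix $\Lambda_0,a_0,b_0>0$ and $K\in\mathbb N$. There is a polynomial $\mathsf p$ such that $P=\mathsf p(L,A,B)$ is non-negative, satisfies (1.1) and (1.2) for some $m$, and*
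$$\mathsf p(\Lambda,a,b)^{1/m}=\mu(a,b)\bigl(1+O(\rho^K)\bigr)\tag{2.1}$$
*whenever $(\lambda^{-2}\Lambda,\lambda^{-m_A}a,\lambda^{-m_B}b)$ is within a small distance $\rho$ of $(\Lambda_0,a_0,b_0)$ for some $\lambda>0$.*

*Proof.* Put $s=(a^2\Lambda^{-m_A},b^2\Lambda^{-m_B})$, and let $s_0$ be its value at $(\Lambda_0,a_0,b_0)$. Then $\mu=\Lambda^{1/2}\mu_0(s)$ with $\mu_0$ smooth and positive near $s_0$. Take $m=4K\max(m_A,m_B)$, and let $T$ be the Taylor polynomial of degree $K$ of $\mu_0^{m/2}$ at $s_0$. Set
$$\mathsf p=\Lambda^{m/2}\bigl(T(s)^2+|s-s_0|^{2K}\bigr),$$
with the Euclidean norm on $\mathbb R^2$. This is a polynomial of weighted degree $m$, and it satisfies (2.1).

The expression in parentheses is bounded below on $\mathbb R^2$ by a positive constant. Hence $P\ge0$ and $\|L^{m/2}u\|\le C\|Pu\|$. By the Rothschild–Stein estimates [17], $L^{m/2}$ satisfies (1.2), and so does $P$. ∎

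### 2.2. A model in dimension three

*Proof of Theorem 1.2(i).* On $\mathbb R^3$ take the fields
$$\partial_x,\qquad x^{r-1}\partial_z,\qquad\partial_y,\qquad y^r\partial_z.$$
At the origin the step is $r$ and $Q=r+2$. Put
$$A=D_y^2+y^{2r}D_z^2,\qquad B=D_z,\qquad\mu(a,b)=a^{(r+1)/2}/b.$$
The Fourier transform in $z$ and separation of variables diagonalize $L,A,B$ simultaneously.

Let $E'$ and $\phi>0$ be the lowest eigenvalue and normalized eigenfunction of $D_x^2+x^{2r-2}$. Let $\psi$ be a normalized even eigenfunction of $D_y^2+y^{2r}$ with a large eigenvalue $E$. The WKB formula gives $\psi(0)^2\asymp E^{-1/(2r)}$. For $\zeta>0$ the function
$$\zeta^{\frac1{2r}+\frac1{2(r+1)}}\,\phi(\zeta^{\frac1r}x)\,\psi(\zeta^{\frac1{r+1}}y)\,e^{i\zeta z}$$
is normalized in $L^2(dx\,dy)$ and has joint eigenvalues
$$b=\zeta,\qquad a=E\zeta^{2/(r+1)},\qquad\Lambda=a+E'\zeta^{2/r}.$$
The number $\lambda:=\mu(a,b)=E^{(r+1)/2}$ does not depend on $\zeta$.

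Fix $0<\gamma<\min(\varepsilon,1)$ and restrict $\zeta$ by $|\zeta\lambda^{-r}-1|\le\lambda^{-\gamma}$. Apply Proposition 2.1 at $(E'+1,1,1)$ with $\gamma K\ge2$. On all these functions $P^{1/m}$ takes values between $\lambda_\pm=\lambda(1\pm C\lambda^{-2})$. Integrating in $\zeta$, we get
$$e(0,0,\lambda_+)-e(0,0,\lambda_-)\ge c\,\lambda^{r-\gamma}\cdot\lambda^{1+\frac r{r+1}}\cdot\lambda^{-\frac1{r(r+1)}}=c\,\lambda^{Q-\frac1r-\gamma}.$$
The main term in (1.4) changes only by $O(\lambda^{Q-2})$ on this interval. ∎

### 2.3. A model on a nilmanifold

Let $k=r-3\ge1$. Take coordinates $y,g_0,\dots,g_k\in\mathbb C$ and $s,t_0,\dots,t_{k-1},\tau\in\mathbb R$. With holomorphic derivatives $\partial_y,\partial_{g_j}$, put
$$X=\partial_y+\sum_{j<k}g_{j+1}\partial_{g_j}+g_0\partial_\tau,\qquad G_j=\partial_{g_j},$$
$$S=\partial_s+\sum_{j<k-1}t_{j+1}\partial_{t_j}+t_0\partial_\tau,\qquad T_j=\partial_{t_j}.$$
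Then $[G_j,X]=G_{j-1}$ and $[T_j,S]=T_{j-1}$, where $G_{-1}=T_{-1}=\partial_\tau$. The real and imaginary parts of these fields, together with $\partial_\tau$, span the left-invariant fields of a nilpotent group $N_0$.

Next put $\phi_j=yg_j+jg_{j-1}$ for $0\le j\le k+1$, with $g_{-1}=g_{k+1}=0$. We have
$$X\phi_j=\phi_{j+1},\quad\phi_{k+2}=0,\quad G_j\phi_j=y,\quad G_j\phi_{j+1}=j+1,\quad Xy=1,\tag{2.2}$$
and all other $G_i\phi_j$ vanish. So the real span $\mathcal V$ of $1$ and of the real and imaginary parts of $y,\phi_0,\dots,\phi_{k+1}$ is a module over the Lie algebra of $N_0$.

Let $N=\mathcal V\rtimes N_0$. This nilpotent group has rational structure constants, so it has a cocompact lattice $\Gamma$. Moreover, $\Gamma$ meets the rational abelian normal subgroup $\mathcal A=\exp(\mathcal V+\mathbb R\partial_\tau)$ in a rational lattice, and projects onto a lattice of $N/\mathcal A$; see [4, Chapter 5]. Our manifold is
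$$M=(\Gamma\backslash N)\times(\mathbb R/2\pi\mathbb Z),$$
with coordinate $\sigma$ on the circle.

Let $\mathsf Z,\mathsf Y,\mathsf F_j$ be $-i$ times the complex left-invariant fields corresponding to $1,y,\phi_j$. They commute with one another, and their commutators with $X,G_j$ are given by (2.2). As generating fields we take the real and imaginary parts of $X,G_k,\mathsf F_0$, together with $S,T_{k-1},\partial_\sigma$. Then
$$L=X^*X+G_k^*G_k+\mathsf F_0^*\mathsf F_0-S^2-T_{k-1}^2-\partial_\sigma^2.$$

The weights are as follows.

| Field | $X,S,\partial_\sigma$ | $G_j$ | $T_j$ | $\partial_\tau$ | $\mathsf F_j$ | $\mathsf Y$ | $\mathsf Z$ |
|---|---|---|---|---|---|---|---|
| Weight | $1$ | $k+1-j$ | $k-j$ | $k+1$ | $j+1$ | $k+2$ | $k+3$ |

Indeed, each field is obtained from commutators of the indicated length, and weights are subadditive under brackets. They are additive except in $[G_0,X]=\partial_\tau$ and its conjugate. Thus the step is $r$, and
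$$Q=2(k+2)r+r+k+4+Q',\qquad Q'=1+\tfrac12k(k+1).\tag{2.3}$$

Define
$$\mathsf E=\mathsf YX-\sum_{j=0}^k\mathsf F_{j+1}G_j-\mathsf F_0\partial_\tau,\qquad\mathsf C=\sum_{j=0}^{k+1}\frac{(-\mathsf Y)^j\,\mathsf Z^{k+1-j}\,\mathsf F_j}{j!},$$
$$A=\mathsf E+\mathsf E^*,\qquad B=(\mathsf C^*-\mathsf C)\partial_\tau.$$

**Proposition 2.2.** *The operators $L,A,B$ are symmetric and commute. The orders of $A$ and $B$ are at most $m_A=r$ and $m_B=(k+2)r-1$.*

*Proof.* The orders follow from the table. By (2.2), the terms of $[X,\mathsf C]$ and of $[G_j,\mathsf C]$ cancel in pairs. All remaining fields commute with each term of $\mathsf C$. So $\mathsf C$ and $B$ commute with all left-invariant fields, and $B$ is symmetric.

Again by (2.2),
$$[\mathsf E,X]=-\mathsf ZX,\qquad[\mathsf E,G_k]=(k+1)\mathsf ZG_k,\qquad[\mathsf E,\mathsf F_0]=0,$$
while $\mathsf E$ commutes with $X^*,G_k^*,\mathsf F_0^*,S,T_{k-1},\partial_\sigma$. Thus for each $V\in\{X,G_k,\mathsf F_0\}$ there is a real $c_V$ with
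$$[A,V]=c_V\mathsf ZV,\qquad[A,V^*]=-c_V\mathsf ZV^*.$$
Hence $[A,V^*V]=0$ and $[A,L]=0$. ∎

Since $L$ has discrete spectrum, $L^2(M)$ has an orthonormal basis of smooth joint eigenfunctions of $L,A,B,D_\sigma$.

Fix $0<\gamma<1/10$. For a large integer $n$ put
$$\lambda=n^{k+1},\qquad\theta=n^{-2}\lambda^{-3\gamma},\qquad\beta_0=\frac1{k+1}.$$

**Proposition 2.3.** *There are constants $\Lambda_0,c>0$ such that $L,A,B$ have at least $c\lambda^{Q-2\gamma}n^{-2}\theta$ orthonormal joint eigenfunctions with eigenvalues*
$$\Lambda=\Lambda_0\lambda^2\bigl(1+O(\lambda^{-\gamma})\bigr),\qquad a=n\zeta(1+\beta),\qquad b=n\zeta^{k+2}\beta,\tag{2.4}$$
*where $\zeta,\beta$ depend on the eigenfunction and satisfy*
$$|n\zeta\lambda^{-r}-1|\le\lambda^{-\gamma},\qquad|\beta-\beta_0|\le\theta.\tag{2.5}$$

*Proof.* (a) *Fourier modes.* Write elements of $N$ as $\exp(v)n_0$ with $v\in\mathcal V$, $n_0\in N_0$. Consider functions
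$$e^{i\xi(v)+i\omega\tau}u(y,g,s,t),\qquad\xi\in\mathcal V^*,\ \omega\in\mathbb R,\tag{2.6}$$
with $u$ supported in a small fixed neighbourhood of the origin. Put $\zeta=\xi(1)$, $\eta=\xi(y)$ and $\xi_j=\xi(\phi_j)$. If the real and imaginary parts of $\zeta,\eta,\xi_j,\omega$ are integer multiples of a suitable constant, then (2.6) descends to $M$. Different characters give orthogonal functions.

On (2.6) the operators $\mathsf Z,\mathsf Y,\mathsf F_j$ act as multiplication by functions. These are determined by (2.2) and by their values at the origin:
$$\mathsf Z=\zeta,\quad\mathsf Y=\eta+\zeta y,\quad\mathsf F_0=\pi(y)+(\eta+\zeta y)g_0,\quad\mathsf F_j=X^j(\mathsf F_0),$$
where $\pi(y)=\sum_{j\le k+1}\xi_jy^j/j!$. Divide with remainder:
$$\pi(y)=f+(\eta+\zeta y)\pi_1(y),\qquad f\in\mathbb C,\quad\deg\pi_1\le k.$$
The change of variables
$$y\mapsto y+\eta/\zeta,\qquad g_j\mapsto g_j+\pi_1^{(j)}(y),\qquad\tau\mapsto\tau+2\operatorname{Re}\textstyle\int_0^y\pi_1$$
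preserves the fields on $N_0$. We restrict to
$$|\eta|,|\xi_1|,\dots,|\xi_{k+1}|\le\epsilon_0\zeta\tag{2.7}$$
with small $\epsilon_0$, so that this change is close to the identity. In the new variables
$$\mathsf Y=\zeta y,\quad\mathsf F_0=f+\zeta yg_0,\quad\mathsf F_j=\zeta\phi_j\ \ (j\ge1),\quad\sum_{j=0}^{k+1}\frac{(-y)^j\mathsf F_j}{j!}=f.\tag{2.8}$$
Substitution gives
$$\mathsf C=\zeta^{k+1}f,\qquad\mathsf E=\zeta\Bigl(y\partial_y-\sum_{j=0}^k(j+1)g_j\partial_{g_j}\Bigr)-i\omega f.$$
Therefore
$$A=\zeta(\Omega+n_*)+2\omega\operatorname{Im}f,\qquad B=2\omega\zeta^{k+1}\operatorname{Im}f.\tag{2.9}$$
Here $n_*=\frac12(k+1)(k+2)-1$, and $\Omega=-i\partial_\vartheta$ generates the rotations $y\mapsto e^{i\vartheta}y$, $g_j\mapsto e^{-i(j+1)\vartheta}g_j$. The last term of $A$ plays the role of an Aharonov–Bohm flux through $y=0$.

Put $\beta=2\omega\operatorname{Im}f/(n\zeta)$. We use the characters satisfying (2.5), (2.7) and
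$$\lambda^{k+1}\le\omega\le2\lambda^{k+1},\qquad|\operatorname{Re}f|\le\lambda^2.$$
For them $|f|\le C\lambda^2$.

(b) *Trial functions.* Let $\chi\in C_0^\infty(-1,1)$ equal $1$ near $0$. For integers $\nu\in[n,2n]$ put
$$u_\nu(y,g)=e^{i(n-n_*)\arg y}\,\chi(\lambda|y|-2\nu)\prod_{j=0}^k\chi\bigl(\lambda^{-j-1}|\mathsf F_j|\bigr).$$
The functions $|\mathsf F_j|$ are rotation invariant. By (2.9), $u_\nu$ is an exact eigenfunction of $A$ and $B$ with the eigenvalues (2.4).

On its support $|y|\asymp n/\lambda$ and $|\zeta y|\asymp\lambda^{k+2}$. From (2.8) we obtain there
$$|g_j|\le C(n/\lambda)^{k+1-j},\qquad|\omega g_0|\le C\lambda,\qquad|\mathsf F_{k+1}|\le C\lambda^{k+2}.$$
In particular, the support shrinks to the origin. By (2.2),
$$|Xu_\nu|+|G_ku_\nu|+|\mathsf F_0u_\nu|\le C\lambda,$$
where $\partial_\tau$ is replaced by $i\omega$. The map $g\mapsto(\mathsf F_0,\dots,\mathsf F_k)$ has Jacobian $|\zeta y|^{2k+2}$. Hence $|u_\nu|=1$ on a fixed proportion of the support, and the three functions above have norms at most $C\lambda\|u_\nu\|$.

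In the remaining variables take
$$u'(s,t)=\chi(\lambda s)\prod_{j<k}\chi(\lambda^{k-j}t_j).$$
Then $\|Su'\|+\|T_{k-1}u'\|\le C\lambda\|u'\|$. Modulo $\tau$, the variables $(s,t)$ form a homogeneous group of homogeneous dimension $Q'$. So $e^{i\omega\tau}u'$ has at least $c\lambda^{Q'}$ left translates with disjoint supports in our neighbourhood. They satisfy the same estimate.

Multiply these translates by the functions $u_\nu$. Any two of the resulting trial functions have different characters or disjoint supports. Thus
$$\langle Lu,u\rangle\le C_0\lambda^2\|u\|^2$$
on their span.

(c) *Counting.* Apply the min-max principle in each joint eigenspace of $A,B$ within $\ker D_\sigma$. We obtain at least as many joint eigenfunctions with $\Lambda\le C_0\lambda^2$ as there are trial functions. Each can be multiplied by $c\lambda^{1-\gamma}$ different exponentials in $\sigma$ so that (2.4) holds with $\Lambda_0=2C_0$.

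When $\xi_0$ runs over a lattice, $f$ runs over a translate of it. The admissible $f$ fill a rectangle with sides comparable to $\lambda^2$ and $\theta\lambda^2\gg1$. Up to constants, the numbers of choices are:

| Parameter | Number of choices |
|---|---|
| $\zeta$ | $\lambda^{r-\gamma}/n$ |
| $\eta,\xi_1,\dots,\xi_{k+1}$ | $(\lambda^r/n)^{2k+4}$ |
| $\omega$ | $\lambda^{k+1}$ |
| $\xi_0$ | $\theta\lambda^4=\theta\lambda^2n^{2k+2}$ |
| $\nu$ | $n$ |
| translate of $u'$ | $\lambda^{Q'}$ |
| frequency in $\sigma$ | $\lambda^{1-\gamma}$ |

By (2.3) their product is $\lambda^{Q-2\gamma}n^{-2}\theta$. ∎

*Proof of Theorem 1.3.* By Proposition 2.2, the function $\mu(a,b)=a^{k+2}/b$ has the homogeneity required in Proposition 2.1. On the eigenvalues (2.4)
$$\mu=n^{k+1}\frac{(1+\beta)^{k+2}}\beta=c_k\lambda\bigl(1+O(\theta^2)\bigr),$$
because $\beta_0$ is a critical point of this function of $\beta$.

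Apply Proposition 2.1 at $(\Lambda_0,1+\beta_0,\beta_0)$, with $K$ so large that $\lambda^{-\gamma K}\le\theta^2$. For $\lambda_\pm=c_k\lambda(1\pm C\theta^2)$ we get
$$\mathsf N(\lambda_+)-\mathsf N(\lambda_-)\ge c\lambda^{Q-5\gamma}n^{-4},\qquad\lambda_+^Q-\lambda_-^Q\le C\lambda^{Q-6\gamma}n^{-4}.$$
Since $n=\lambda^{1/(r-2)}$, it remains to take $5\gamma<\varepsilon$. ∎

### 2.4. Sums of squares

Proposition 2.1 raises the order of the operator. To stay with sums of squares, we produce the required polynomial as the lowest eigenvalue of an auxiliary Schrödinger operator.

Let $r\ge3$ and $k\ge6$. The auxiliary variables are
$$q=(v,t,u,x)\in\mathbb R^2\times\mathbb R\times\mathbb R^2\times\mathbb R^{k+1}.$$
Norms of vectors in this subsection are Euclidean. For $\kappa>0$ and $\theta\in\mathbb R^k$ put
$$c_1=t^{r-2}(u_1+\kappa t),\qquad c_2=t^{r-2}u_2,\qquad c_3=(t^2+|v|^2)^{\frac{r-3}2}(t^2-|v|^2),$$
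$$c_4=t^{r-3}(tx_1+t^2-|u|^2),\qquad c_{j+3}=t^{r-3}(tx_j-x_1x_{j-1})\quad(2\le j\le k+1),$$
$$W=t^{r-2}\Bigl(t+\sum_{j=1}^k\theta_jx_j+x_{k+1}\Bigr),\qquad\mathbf A=t^{r-2}(-v_2,v_1,0,\dots,0).$$
For $\nu>0$ and $\ell\in\mathbb N$ consider, in the variables $(q,y,z)$,
$$\begin{aligned}P={}&\nu\ell^{-1}|D_q-\ell\mathbf AD_z|^2+\nu\ell(D_y-c_1D_z)^2\\&+\Bigl(\nu\ell(y^r-c_2)^2+\nu\ell\sum_{j\ge3}c_j^2+\nu|q|^{2r-2}+W^2\Bigr)D_z^2.\end{aligned}\tag{2.10}$$

Both $c_3^2$ and $|q|^{2r-2}$ are sums of squares of homogeneous polynomials of degree $r-1$. So $P$ is a sum of squares of polynomial fields. The term $|q|^{2r-2}D_z^2$ makes $\partial_z$ a multiple of a commutator of length $r$ everywhere. All coefficients of $\partial_z$ vanish at the origin to order at least $r-1$. Hence the origin has step $r$, and the coordinates are privileged, with weight $r$ for $z$ and weight $1$ for $q,y$.

We realize $P$ as the direct integral of the essentially self-adjoint magnetic Schrödinger operators $P_\zeta$ obtained by putting $D_z=\zeta$. For $\zeta>0$ the substitution
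$$q\mapsto\zeta^{-1/r}q,\qquad y\mapsto\zeta^{-(r-1)/r^2}y$$
transforms $P_\zeta$ into
$$\hbar^{-2r}\mathcal H(\hbar D_y,y^r),\qquad\hbar=\zeta^{-1/r^2},\tag{2.11}$$
where
$$\mathcal H(\eta,s)=\nu\Bigl(\ell^{-1}|D_q-\ell\mathbf A|^2+\ell\sum_{j\ge1}(c_j-a_j)^2+|q|^{2r-2}\Bigr)+W^2.$$
Here $a_1=\eta$, $a_2=s$, and all other $a_j$ are zero.

We restrict $\mathcal H$ to functions of angular momentum $\ell$ in $v$. Put $\rho=|v|$, $c_0=\rho^{-1}-t^{r-2}\rho$ and $a_0=0$. The restriction is the *real* operator
$$\mathcal H(\eta,s)=\nu\bigl(-\ell^{-1}\Delta+\ell|c-a|^2+|q|^{2r-2}\bigr)+W^2,\tag{2.12}$$
acting on functions of $(\rho,t,u,x)$. Its spectrum is discrete and its domain does not depend on $(\eta,s)$. Let $F(\eta,s)$ be its lowest eigenvalue.

**Proposition 2.4.** *One can choose $\kappa,\nu,\ell,\theta$ with the following properties.*

*(i) Near the circle $(\eta-\kappa)^2+s^2=1$ the eigenvalue $F$ is simple.*

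*(ii) For $E$ near $1$, the equation $F(\eta,y^r)=E$ defines in this region a regular closed curve $\Gamma_E$, which crosses $y=0$ transversally at two points.*

*(iii) The area $S(E)$ enclosed by $\Gamma_E$ satisfies $S'>0$ and*
$$\Phi(E):=E\,S(E)^{-2r}=\Phi(1)+O(|E-1|^{k+1}).\tag{2.13}$$

*Proof.* (a) Put
$$g_\theta(\sigma)=1+\sum_{j=1}^k\theta_j(\sigma-1)^j+(\sigma-1)^{k+1}.$$
Choose $\theta^0$ so that $g_{\theta^0}(\sigma)=\sigma^{(r+1)/2}+O(|\sigma-1|^{k+1})$. We keep $\theta$ near $\theta^0$ and $\sigma:=(\eta-\kappa)^2+s^2$ near $1$.

The equation $c=a$ means
$$\rho=1,\quad t^r=1,\quad u=(\eta-\kappa t,s),\quad x_j=t(|u|^2-1)^j.$$
So there is one well with $t=1$ and, for even $r$, a second with $t=-1$. At both, $W^2=g_\theta(|u|^2)^2$. We fix $\k$appa so large that $W^2\ge4$ at the second well.

The wells are nondegenerate. Indeed, the Jacobian of $(c_0,c_3)$ in $(\rho,t)$ is a positive multiple of $-2rt$, and the remaining equations are triangular. Further, $|c-a|$ is bounded below outside any neighbourhood of the wells. Smallness of $c_0$ and $c_3$ forces $\rho$ and $t^r$ to be near $1$, and the other equations then determine $u$ and $x$ successively.

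(b) Fix a small $\nu$ and let $\ell\to\infty$. The harmonic approximation, by localization near the wells as in [19], gives
$$F\to F_0=g_\theta(\sigma)^2+\nu\bigl(\operatorname{tr}|c'(q_*)|+|q_*|^{2r-2}\bigr)$$
uniformly, where $q_*$ is the first well. It also shows that $F$ is simple, and that its distance from the rest of the spectrum is bounded below uniformly in large $\ell$.

This convergence holds with all derivatives in $(\eta,s,\theta)$. To see it, fix a value $a^0$. For $a$ near $a^0$ choose diffeomorphisms $\Theta_a$, smooth in $a$, such that
$$c\circ\Theta_a-a=c-a^0\quad\text{near the wells}.$$
We take $\Theta_a$ to be the identity for $a=a^0$ and outside small neighbourhoods of the wells. Make the corresponding unitary change of variables in (2.12).

The large potential $\ell|c-a|^2$ is now independent of $a$ near the wells. Elsewhere its derivatives in $a$ are bounded by a constant times itself, by (a). Hence each derivative of the quadratic form in $(a,\theta)$ is bounded by a constant times the form of $\mathcal H+1$, uniformly in $\ell$. Together with the uniform gap, this bounds all derivatives of $F$. The claim follows from the Arzelà–Ascoli theorem.

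(c) If $F$ is replaced by $g_\theta(\sigma)^2$, then $\Gamma_E$ is the curve $(\eta-\kappa)^2+y^{2r}=\sigma(E)$, where $g_\theta(\sigma(E))^2=E$. In that case $\Phi(E)=CE\,\sigma(E)^{-r-1}$. So the map
$$\theta\mapsto\bigl(\Phi'(1),\dots,\Phi^{(k)}(1)\bigr)$$
vanishes at $\theta^0$. It is a local diffeomorphism, since the $k$-jet of $g_\theta$ can be recovered smoothly from that of $\Phi$.

By (b), this zero and properties (i), (ii), $S'>0$ persist for the true $F$, if we take first $\nu$ small and then $\ell$ large. ∎

These parameters are now fixed. The next step is an adiabatic reduction of a standard kind; compare [14].

**Proposition 2.5.** *Let $E$ be near $1$ and $S(E)=2\pi\hbar(n+\frac12)$ with $n\in\mathbb N$ large. There is a function $U(q,y)$ such that, uniformly in $E$ and $n$,*
$$\|U\|\le C,\qquad\|(\mathcal H(\hbar D_y,y^r)-E)U\|\le C\hbar^2,\qquad\int_{|q|\le R,\,|y|\le R\hbar}|U|^2\ge c\hbar.\tag{2.14}$$

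*Proof.* Regard $\mathcal H$ and $F$ as functions of $(y,\eta)$ near $\Gamma_1$. Let $\phi(y,\eta)$ be the positive normalized ground state. With $\#$ denoting the Weyl product,
$$\mathcal H\#(\phi+\hbar\phi_1)-(\phi+\hbar\phi_1)\#F=\hbar\Bigl((\mathcal H-F)\phi_1+\frac1{2i}\{\mathcal H+F,\phi\}\Bigr)+O(\hbar^2).$$
Since $\phi$ is real and normalized, $\langle\{F,\phi\},\phi\rangle=0$. Differentiating $(\mathcal H-F)\phi=0$ and using reality again, we find
$$\langle\{\mathcal H-F,\phi\},\phi\rangle=\langle\phi_\eta,(\mathcal H-F)\phi_y\rangle-\langle\phi_y,(\mathcal H-F)\phi_\eta\rangle=0.$$
So a smooth $\phi_1$ can be chosen to cancel the term of order $\hbar$.

Cut off $\phi$, $\phi_1$ and $F$ outside a neighbourhood of $\Gamma_1$. Under our Bohr–Sommerfeld condition, Maslov's construction [6] gives a normalized Lagrangian state $f$ on $\Gamma_E$ with $\|(F^{\mathsf w}-E)f\|=O(\hbar^2)$. Its principal symbol is the invariant half-density. Then
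$$U=(\phi+\hbar\phi_1)^{\mathsf w}f$$
has the first two properties in (2.14).

Near $y=0$, up to $O(\hbar)$ in $L^2$,
$$U=\sum_\pm b_\pm(y)\,e^{i\varphi_\pm(y)/\hbar}\,\phi(y,\varphi_\pm'(y)),\qquad|b_\pm(0)|\asymp1,\quad\varphi_+'(0)\ne\varphi_-'(0).$$
Substituting $y=\hbar y'$ and taking $R$ large gives the third property. ∎

*Proof of Theorem 1.2(ii).* Choose $k$ so that $\gamma:=2/(k+1)<\min(\varepsilon,1/3)$. Fix a large $n$, let $|E-1|\le n^{-\gamma}$, and define $\hbar$ by $S(E)=2\pi\hbar(n+\frac12)$. By (2.13),
$$\hbar^{-2r}E=\lambda^2\bigl(1+O(n^{-2})\bigr),\qquad\lambda^2:=\bigl(2\pi(n+\tfrac12)\bigr)^{2r}\Phi(1).$$
Thus $\lambda\asymp n^r$, and $\zeta=\hbar^{-r^2}\asymp\lambda^r$ runs over an interval of length comparable to $\lambda^rn^{-\gamma}$.

Put $\lambda_\pm=\lambda(1\pm n^{-4/3})$, and let $\Pi_\zeta$ be the spectral projector of $P_\zeta$ on $(\lambda_-^2,\lambda_+^2]$. Return $U$ unitarily to the original variables. By (2.11) and (2.14),
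$$\|(1-\Pi_\zeta)U\|\le Cn^{-2/3}\ll n^{-1/2}.$$
The region in (2.14) is contained in $\mathcal B=\{|q|,|y|\le C/\lambda\}$. Hence the Hilbert–Schmidt norm of $\mathbf 1_{\mathcal B}\Pi_\zeta$ is at least $cn^{-1/2}$. With $X=(q,y,0)$,
$$\int_{\mathcal B}\bigl(e(X,X,\lambda_+)-e(X,X,\lambda_-)\bigr)\,dq\,dy=\frac1{2\pi}\int\|\mathbf 1_{\mathcal B}\Pi_\zeta\|_{\rm HS}^2\,d\zeta\ge c\lambda^rn^{-1-\gamma}.$$

The volume of $\mathcal B$ is $C\lambda^{r-Q}$. So at some point the integrand is at least
$$c\lambda^Qn^{-1-\gamma}\asymp\lambda^{Q-(1+\gamma)/r}.$$
Since $\hat e(\cdot,\cdot,1)$ is smooth, the main term $\lambda^Q\hat e(\delta_\lambda X,\delta_\lambda X,1)$ changes only by $O(\lambda^Qn^{-4/3})$ between $\lambda_-$ and $\lambda_+$. This excludes the exponent $1/r+\varepsilon$ in (1.3). ∎

## 3. General case

Put $h=1/\lambda$, $H=h^mP$ and $\hat H=h^m\hat P$. Let $U=\{|x|<\epsilon\}$ be a small box in privileged coordinates.

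### 3.1. Preliminary remarks

We use the regularity theorem for operators satisfying (1.2). It states that, for a distribution $u$ on an open set,
$$X^JPu\in L^2_{\rm loc}\ \ (|J|\le s)\quad\Longrightarrow\quad X^Ju\in L^2_{\rm loc}\ \ (|J|\le s+m).$$
See [17] for sums of squares and [1, 20] in general.

By the closed graph theorem, $P^k$ satisfies (1.2) with $km$ in place of $m$. Apply this estimate to $\Psi(\delta_{1/h}x)$ and let $h\to0$. We see that $\hat P^k$ satisfies it too, with controlled constants. Thus $\hat P$ is itself an operator of the class we consider, and the estimates below apply to it.

**Proposition 3.1.** *Let $0\le\chi\le1$ be smooth and supported in a fixed compact set, with $|(hX)^I\chi|\le C_I$ for all $I$. Then for smooth $u$*
$$\sum_{|J|\le km}\|\chi^{|J|}(hX)^Ju\|\le C\bigl(\|(1+H)^ku\|_{L^2(\operatorname{supp}\chi)}+\|u\|_{L^2(\operatorname{supp}\chi)}\bigr),\tag{3.1}$$
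*where the term with $|J|=0$ is the norm over $\operatorname{supp}\chi$.*

*Proof.* Let $b_j$ be the sum on the left restricted to $|J|\le j$. Integration by parts gives $b_j^2\le Cb_{j-1}b_{j+1}$. Hence $b_{km-1}\le\epsilon' b_{km}+C_{\epsilon'}b_0$ for any $\epsilon'>0$.

The estimate for $P^k$, applied to $\chi^{km}u$ and multiplied by $h^{km}$, gives
$$b_{km}\le C\bigl(\|\chi^{km}(1+H)^ku\|+b_{km-1}\bigr).$$
Now absorb the last term. ∎

Choose commutators $Z_1,\dots,Z_d$ of lengths $w_1,\dots,w_d$ which form a frame at $p$, and hence near $\bar U$. The pull-backs of $h^{w_i}Z_i$ by $\delta_h$ converge to a frame on $\mathbb R^d$.

So (3.1), with a cutoff at scale $h$, and Sobolev's inequality control any prescribed number of derivatives in the rescaled variables. In particular,
$$e_h(x,y):=h^Qe(\delta_hx,\delta_hy,1/h)\quad\text{is bounded in }C^\infty_{\rm loc}(\mathbb R^{2d}).\tag{3.2}$$

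Let $\mathcal D_q$ denote the class of $h$-dependent operators on $U$ of the form $\sum b_J(hX)^J$, with a bounded range of $J$ and with
$$|(hX)^Ib_J|\le C_I(1+|x|/h)^q\qquad\forall I.$$
Clearly $\mathcal D_q\mathcal D_{q'}\subset\mathcal D_{q+q'}$.

Fix $\chi\in C_0^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $p$. Define the skew-symmetric operator
$$A=\chi\,(Y+Q/2)\,\chi,\qquad Y=\sum w_ix_i\partial_{x_i}.$$

**Proposition 3.2.** *We have*
$$[H,A]-m\chi^2H\in h\mathcal D_r,\qquad\hat H\chi-\chi H\in\sum_{j=1}^mh^j\mathcal D_{jr}.\tag{3.3}$$

*Proof.* If $b$ is smooth and $b=O(|x|^j)$, then $X^Ib=O(|x|^{\max(j-|I|,0)})$. Hence $h^{-j}b\in\mathcal D_j$.

Let $V$ be a smooth vector field whose pull-backs by $\delta_t$ stay locally bounded as $t\to0$. Write $V=\sum b_iZ_i$. Pulling back shows that $b_i=O(|x|^{w_i})$. Therefore
$$V=\sum(h^{-w_i}b_i)(h^{w_i}Z_i)\in\mathcal D_r.$$
This applies to $Y$ and to $X_j-\hat X_j$. Since $[\hat X_j,Y]=\hat X_j$, it also applies to $[X_j,Y]-X_j$. Thus
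$$[hX_j,Y]\in hX_j+h\mathcal D_r,\qquad h\hat X_j\in hX_j+h\mathcal D_r.$$

Moreover, $Ya_J$ and $a_J-a_J(p)$ lie in $h\mathcal D_1$. The commutator $[H,\chi]$ and the terms of $H$ with $|J|<m$ lie in $h\mathcal D_0$. Expanding the products gives (3.3). ∎

### 3.2. The resolvent near the spectrum

A *test function* is a function $\psi=h^{-Q/2}\Psi(\delta_{1/h}x)$ with $\Psi\in C_0^\infty(\{|x|\le R\})$. For small $h$, $A\psi$ is again a test function.

Constants may now depend on $R$ and on the norms $\|\Psi\|_{C^N}$, where $N$ depends only on $m$ and $r$. Put
$$\mathsf R(z)=(H-z)^{-1},\qquad G(z;\psi,\psi')=\langle\mathsf R(z)\psi,\psi'\rangle,$$
and define $\hat{\mathsf R},\hat G$ in the same way. We always assume
$$|z|\le2,\qquad\eta:=\operatorname{dist}(z,[0,\infty))\ge\eta_0:=h^{1/r}.$$

**Proposition 3.3.** *If $T\in\mathcal D_q$ and $q\le mr$, then*
$$\|T\mathsf R(z)\psi\|_{L^2(U)}\le C\eta^{-q}\bigl(\|\mathsf R(z)\psi\|+1\bigr).\tag{3.4}$$
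*Here $N$ also depends on the order of $T$. Moreover, the operator $W=[H,A]-mH$ satisfies*
$$\|W\mathsf R(z)\psi\|\le Ch\eta^{-r}\bigl(\|\mathsf R(z)\psi\|+1\bigr).\tag{3.5}$$

*Proof.* Put $n=2m\,r!$. Let $\rho$ be smooth, equal to $\sum x_i^{n/w_i}$ on $U$, positive outside $U$, and constant outside a compact set. For a small constant $\kappa>0$ put
$$\varphi=1+(\kappa\eta/h)^n\rho.$$
Then $|(hX)^I\varphi|\le C_I\kappa\eta\,\varphi$ for $|I|\ge1$. By (3.1), the compactly supported operator $\mathsf E=[H,\varphi]\varphi^{-1}$ satisfies
$$\|(1+H)^k\mathsf Ev\|\le C_k\kappa\eta\,\|(1+H)^{k+1}v\|.$$

Let $u=\mathsf R(z)\psi$ and $v=\varphi u$. These functions are smooth and belong to the domain of every power of $H$. We have
$$(H-z)v=\varphi\psi+\mathsf Ev.$$
For any fixed $k$ and small enough $\kappa$, induction gives $\|(1+H)^kv\|\le C(\|v\|+1)$.

Since $\varphi-1=O(\eta)$ on $\operatorname{supp}\psi$, we also have
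$$\|v\|\le\|\mathsf R(z)\psi\|+\eta^{-1}\bigl(\|(\varphi-1)\psi\|+\|\mathsf Ev\|\bigr)\le\|u\|+C+C\kappa\|v\|.$$
Consequently $\|(1+H)^kv\|\le C(\|u\|+1)$.

Now $T\varphi^{-1}\in\eta^{-q}\mathcal D_0$, so (3.1) gives (3.4). For (3.5), by (3.3) it remains to estimate $(1-\chi^2)Hu=z(1-\chi^2)u$. For this we use
$$(1-\chi^2)\varphi^{-1}\le C(h/\eta)^n\le Ch\eta^{-r}.\qquad∎$$

**Proposition 3.4.** *For test functions $\psi,\psi'$,*
$$|G(z;\psi,\psi')|\le C,\qquad|G(z;\psi,\psi')-\hat G(z;\psi,\psi')|\le Ch\eta^{-r},\tag{3.6}$$
*provided either $z=1\pm i\eta$ with $\eta_0\le\eta\le1$, or $\eta\ge1$.*

*Proof.* (a) Put $u=\mathsf R(z)\psi$ and $v=\mathsf R(\bar z)\psi'$. Then
$$\langle[H,A]u,v\rangle=-G(z;A\psi,\psi')-G(z;\psi,A\psi'),\qquad\langle Hu,v\rangle=G+z\partial_zG.$$
Hence
$$m(G+z\partial_zG)+G(z;A\psi,\psi')+G(z;\psi,A\psi')=-\langle Wu,v\rangle.\tag{3.7}$$

(b) Let $\psi'=\psi$ and $z=1\pm i\eta$. Then $\|u\|^2=\|v\|^2\le|G|/\eta$. By (3.5) and (3.7),
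$$|\partial_\eta G|\le C\bigl(\eta^{-1/2}+h\eta^{-r-1}\bigr)(1+|G|).$$
The integral of $\eta^{-1/2}+h\eta^{-r-1}$ over $[\eta_0,1]$ is bounded, and $G=O(1)$ for $\eta\ge1$. Gronwall's inequality and polarization give the first estimate in (3.6). It follows that
$$\|\mathsf R(z)\psi\|\le C\eta^{-1/2},\qquad|\langle Wu,v\rangle|\le Ch\eta^{-r-1}.\tag{3.8}$$
The same estimates hold for $\hat H$.

(c) We have
$$G-\hat G=\bigl\langle(\hat H\chi-\chi H)\mathsf R(z)\psi,\ \hat{\mathsf R}(\bar z)\psi'\bigr\rangle.$$
Since $h\eta^{-r}\le1$, it follows from (3.3), (3.4) and (3.8) that
$$|G-\hat G|\le Ch\eta^{-r-1}.\tag{3.9}$$
This suffices for $\eta\ge1$.

To gain one power of $\eta$, subtract the identities (3.7) for $H$ and $\hat H$. Use (3.8), and use (3.9) for the pairs $(\psi,\psi')$, $(A\psi,\psi')$ and $(\psi,A\psi')$. We obtain
$$|\partial_\eta(G-\hat G)|\le Ch\eta^{-r-1}.$$
Integration from $\eta=1$ gives (3.6). ∎

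### 3.3. Proof of Theorem 1.1

(a) *The Tauberian step.* Let $d\sigma$ be the spectral measure of $H$ for a test function $\psi$, and write $G(z)=G(z;\psi,\psi)$. Let $\mathcal C$ be the polygonal path through
$$1+i\eta_0,\quad1+i,\quad-1+i,\quad-1-i,\quad1-i,\quad1-i\eta_0.$$
For each $j\ge0$ we have the following form of Pleijel's formula:
$$\int_{[0,1]}\tau^j\,d\sigma=-\frac1{2\pi i}\int_{\mathcal C}z^jG(z)\,dz+O\bigl(\eta_0|G(1+i\eta_0)|+\eta_0\|\psi\|^2\bigr).\tag{3.10}$$

To verify it, close $\mathcal C$ by a vertical segment and apply Cauchy's formula to $z^j/(z-\tau)$. With $s=(1-\tau)/\eta_0$, the segment contributes
$$\frac1\pi\arctan\frac1s+O(\eta_0)=\frac1\pi\,\frac s{1+s^2}+O\Bigl(\frac1{1+s^2}+\eta_0\Bigr).$$
The integrals of $s/(1+s^2)$ and $1/(1+s^2)$ against $d\sigma$ equal $-\eta_0\operatorname{Re}G(1+i\eta_0)$ and $\eta_0\operatorname{Im}G(1+i\eta_0)$. The latter also bounds a possible atom at $\tau=1$. This proves (3.10).

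Subtract the formulas (3.10) for $H$ and $\hat H$. Since $r\ge2$, (3.6) bounds the difference by
$$C\eta_0+Ch+C\int_{\eta_0}^1h\eta^{-r}\,d\eta\le Ch^{1/r}.$$

Let $P_h$ be $H$ written in the rescaled variables, and identify kernels with their operators. Write $\hat e$ for $\hat e(\cdot,\cdot,1)$. By polarization, for all $i,j\ge0$,
$$\bigl|\langle e_hP_h^i\Psi,P_h^j\Psi'\rangle-\langle\hat e\hat P^i\Psi,\hat P^j\Psi'\rangle\bigr|\le C_{ij}h^{1/r}\|\Psi\|_{C^N}\|\Psi'\|_{C^N}.$$
It is essential that $N$ does not depend on $i,j$.

The coefficients of $P_h-\hat P$ are $O(h)$ in $C^\infty_{\rm loc}$. By (3.2) we may therefore replace $P_h$ by $\hat P$:
$$\bigl|\langle(e_h-\hat e)\hat P^i\Psi,\hat P^j\Psi'\rangle\bigr|\le C_{ij}h^{1/r}\|\Psi\|_{C^N}\|\Psi'\|_{C^N}.\tag{3.11}$$
By approximation this holds for compactly supported $\Psi,\Psi'\in C^N$, with $\hat P^i\Psi$ and $\hat P^j\Psi'$ understood as distributions.

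(b) *Passage to pointwise estimates.* Let $f$ be a derivative of fixed order of the Dirac mass at a point $x$ with $|x|\le R$. By (3.1) for $\hat P$, $f$ is a bounded functional on the domain of some $\hat P^{k_0}$. So for large $k$ the function
$$\Phi=(1+\hat P)^{-k}f$$
is bounded in $L^2\cap C^N_{\rm loc}$, uniformly in $x$. Away from $x$ it solves $(1+\hat P)^k\Phi=0$. It is therefore smooth there, and (3.1) bounds all its derivatives locally.

Take $\chi_1\in C_0^\infty(\mathbb R^d)$ equal to $1$ on $\{|x|\le R+1\}$. Then
$$f=(1+\hat P)^k\Psi_1+\Psi_0,\qquad\Psi_1=\chi_1\Phi,\quad\Psi_0=-[(1+\hat P)^k,\chi_1]\Phi.$$
The functions $\Psi_0,\Psi_1$ are bounded in $C^N$ and supported in a fixed compact set. Using such a representation in each argument of (3.11) gives (1.3), and hence (1.4).

(c) *Uniformity.* On an equiregular manifold the frame $Z_i$ and the privileged coordinates can be chosen, locally, to depend smoothly on $p$. The constants above depend only on bounds for these choices and for the coefficients, and on the constants in (3.1). For $\hat P$ the latter are inherited from $P$. So (1.4) is locally uniform in $p$, and integration gives (1.5). ∎

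## 4. Consequences and final remarks

**Remark 4.1.** Let $M$ be closed, and let $u_j$ be an orthonormal basis of eigenfunctions with $Pu_j=\lambda_j^mu_j$. At a point $p$ of step $r\ge2$, (1.4) gives
$$\sum_{|\lambda_j-\lambda|\le\lambda^{1-1/r}}|u_j(p)|^2\le C\lambda^{Q-1/r}.$$
In particular $|u_j(p)|\le C\lambda_j^{Q/2-1/(2r)}$ for large $j$. In the equiregular case this is a bound in $L^\infty(M)$.

**Remark 4.2.** Each example in Section 2 places too much spectral mass in a short interval. Hence the remainders cannot be improved by adding terms $c_j\lambda^{Q-j}$ to the main part, or any other correction whose derivative in $\lambda$ is $O(\lambda^{Q-1})$.

**Remark 4.3.** For $r\ge4$, let $\kappa_r$ be the supremum of the exponents $\kappa$ such that
$$\mathsf N(\lambda)=c_M\lambda^Q+O(\lambda^{Q-\kappa})$$
for all operators considered here on all closed equiregular manifolds of step $r$. Theorems 1.1 and 1.3 give
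$$\frac1r\le\kappa_r\le\frac4{r-2}.$$
This determines the order of magnitude of $\kappa_r$, but not its value. Our arguments also do not determine the best exponent for equiregular sums of squares, or the best pointwise exponent for sums of squares of step two.
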